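\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\mn}{\mathfrak{m}}
\newcommand{\wto}{\rightsquigarrow}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Co}{Corollary}
\newtheorem*{ThA}{Theorem 1$'$}
\newtheorem*{ThB}{Theorem 2$'$}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Ex}{Example}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\title{Necessity of normal hyperbolicity for smooth persistence\\ of invariant manifolds}
\author{Claude}
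\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the converse of the $C^r$ persistence theorem for normally hyperbolic invariant manifolds (NHIMs).
For every integer $r\geq 2$, a compact invariant manifold persists as an isolated $C^r$ manifold under $C^r$-small perturbations if and only if it is $r$-normally hyperbolic.
Ma\~n\'e proved this for $r=1$ in 1978, and the question for $r>1$ had remained open.
The result holds for flows and for diffeomorphisms, in all dimensions, and with no assumption on the dynamics inside the manifold.
We then show that loss of smoothness is generic: for a $C^r$ generic vector field, a NHIM is of class $C^r$ only if it is $r$-normally hyperbolic.
As an application, persistence of an attracting manifold is by itself enough to linearize the flow topologically on its whole basin.
\end{abstract}

\tableofcontents

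\section{Introduction}

An invariant manifold is of use in a model only if it survives small errors in the model.
The standard guarantee is normal hyperbolicity.
Roughly, a compact invariant manifold $M$ is an $r$-normally hyperbolic invariant manifold ($r$-NHIM) if the linearized flow is hyperbolic transverse to $M$, at rates more than $r$ times the rates of contraction and expansion along $M$.
Fenichel \cite{Fen71} and Hirsch, Pugh and Shub \cite{HPS77} proved that such a manifold persists: after a $C^r$-small perturbation, the orbits that stay near $M$ for all time form a $C^r$ manifold which is $C^r$-close to $M$.
Much further structure rests on the same hypothesis.
For instance, Eldering, Kvalheim and Revzen \cite{EKR18} showed that the whole basin of a normally attracting invariant manifold (NAIM) is a disk bundle, on which the flow is topologically conjugate to its linearization.

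One would therefore like to know whether the hypothesis is the right one.
For $r=1$ it is.
Ma\~n\'e \cite{Man78} proved that a manifold which persists under $C^1$-small perturbations of a diffeomorphism is a $1$-NHIM, and there are analogous results for flows due to Osipenko (see \cite[\S1.1]{HP18}).\footnote{Necessary conditions for persistence and for smoothness are also studied by Bronstein and Kopanskii \cite[Ch.~V]{BK94}. To our knowledge, persistence there includes persistence under $C^1$-small perturbations.}
Eldering \cite[\S1.2.1]{Eld13} records the converse for $r>1$ as open, and asks in \cite[\S1.1.1]{Eld13} whether loss of smoothness is generic for NHIMs.
Berger and Bounemoura \cite[Question~1]{BB13} ask, more broadly, when a $C^r$ invariant manifold persists under $C^r$-small perturbations.

There are two difficulties when $r\geq 2$.
First, Ma\~n\'e's theorem cannot serve as a starting point, since $C^r$ persistence says nothing a priori about perturbations that are only $C^1$-small.
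Even the existence of a hyperbolic splitting has to be proved anew.
Second, the classical examples of lost smoothness \cite{Fen71}, \cite[\S1.2.1]{Eld13} use an equilibrium at which the spectral gap fails.
In general the failure is seen only by an invariant measure, and passing from a measure to a closed orbit calls for a closing lemma, which is not available beyond the $C^1$ topology.

In this paper we prove the converse for every integer $r\geq 2$, by an argument that does not close any orbit.

\subsection{Flavor of the results}

Put a ripple of wavelength $1/k$ and height $k^{-r}$ on a small piece of $M$.
As $k\to\infty$, its derivatives of order less than $r$ tend to zero, while its derivatives of order $r$ keep their size.
The ripple is thus invisible to the trajectories and to the linearized flow, but it is visible in the $C^r$ norm.
In the limit the flow transports it linearly.
If $v$ is the normal direction of the ripple and the covector $\xi$ describes its wavefronts, then its $C^r$ size at time $t$ is
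\[
|A^tv|\,|\xi_t|^r,
\]
where $A^t$ is the linearized normal flow and $\xi_t$ is the transported covector.
This is essentially the quantity that $r$-normal hyperbolicity controls.

Ripples can be created and removed by perturbations of a fixed small $C^r$ size, supported in an arbitrarily thin tube around an orbit segment.
The thinness of the tube costs nothing, because we choose the wavelength last.
For this reason recurrence in $M$ causes no trouble.
We use these perturbations to show that, if $M$ persists, every ripple is the sum of one that decays exponentially in the future and one that decays exponentially in the past.

\subsection{Overview of the main results}

We call $M$ \emph{$C^r$ persistent} if it satisfies the conclusion of the persistence theorem described above.
This is Ma\~n\'e's definition with $C^1$ replaced by $C^r$ (Definition~\ref{def:pers}).

\begin{ThA}
Let $r\geq 2$ be an integer.
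A compact connected $C^r$ invariant manifold of a $C^r$ vector field or diffeomorphism is $C^r$ persistent if and only if it is an $r$-NHIM.
\end{ThA}

The proof uses only that the perturbed manifolds are bounded in $C^r$, not that they converge to $M$.
Together with Baire's theorem, this answers the question about generic loss of smoothness in the $C^r$ topology.
For the invariant foliations of Anosov systems, results in this spirit are due to Hasselblatt and Wilkinson \cite{HW99}.

\begin{ThB}
For a $C^r$ generic vector field, a compact NHIM is of class $C^r$ if and only if it is an $r$-NHIM.
\end{ThB}

Two ingredients of the proof come from linear theory.
Oscillating test functions carried by the cotangent flow are a known way to locate the essential spectrum of weighted composition operators; see \cite{GL03} for their essential spectral radius on $C^r$.
The passage from estimates for a forced linear equation to an exponential dichotomy goes back to Perron; see \cite{Cop78,SS74}.
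What is new here is that nonlinear persistence yields such estimates, with no assumption on how fast the perturbed manifold moves with the perturbation.

In \S\ref{sec:prelim} we fix notation and collect some standard tools.
In \S\ref{sec:main} we state and prove the main theorem, leaving manifolds of dimension at most one to Appendix~\ref{app:low}.
Generic loss of smoothness is proved in \S\ref{sec:generic}.
In \S\ref{sec:appl} we turn to attracting manifolds, and in \S\ref{sec:concl} we list what is left open.

\section{Preliminary constructions}\label{sec:prelim}

\subsection{Normal hyperbolicity and persistence}

Throughout, $r\geq 2$ is an integer, $Q$ is a closed $C^\infty$ Riemannian manifold,\footnote{For Theorem~\ref{th:main}, compactness of $Q$ is no restriction: cut off the vector field and double a compact neighborhood.} and $f$ is a $C^r$ vector field on $Q$ with flow $\Phi^t$.
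We write $x_t=\Phi^t(x)$.
Let $M\subset Q$ be a compact connected $C^r$ invariant submanifold without boundary, of dimension $d$.
Let $\mn(L)=\inf_{|v|=1}|Lv|$ denote the minimum norm of a linear map.

As in \cite{HPS77,EKR18}, $M$ is an \emph{$r$-NHIM} if there are a continuous invariant splitting $\T Q|_M=\T M\oplus E^s\oplus E^u$ and constants $C,\kappa>0$ such that, for $x\in M$, $t\geq 0$ and $0\leq i\leq r$,
\begin{equation}\label{eq:nhim}
\|\D\Phi^t|_{E^s_x}\|\leq Ce^{-\kappa t}\,\mn(\D\Phi^t|_{\T_xM})^i,
\qquad
\mn(\D\Phi^t|_{E^u_x})\geq C^{-1}e^{\kappa t}\,\|\D\Phi^t|_{\T_xM}\|^i .
\end{equation}
It is an \emph{$r$-NAIM} if moreover $E^u=0$.

Fix a $C^\infty$ manifold $M_0$ near $M$ and a $C^\infty$ tubular neighborhood of $M_0$, with projection $\pi$, in which $M$ is the image of a $C^r$ section $h_f$.
We regard sections as maps $M_0\to Q$ and call their images \emph{graphs}.
A graph contained in another graph is equal to it.
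For a vector field $g$, let $\Inv(g,U)$ be the set of points whose entire $g$-orbit lies in $U$.

\begin{Def}\label{def:pers}
$M$ is \emph{$C^r$ persistent} if it has a compact neighborhood $U$ such that $M=\Inv(f,U)$, such that $\Inv(g,U)$ is the graph of a $C^r$ section $h_g$ for all $g$ sufficiently $C^r$-close to $f$, and such that $h_g\to h_f$ in $C^r$ as $g\to f$ in $C^r$.
\end{Def}

Let $N=\T Q|_M/\T M$ be the normal bundle, with the quotient norm, and let $A^t$ be the linear flow on $N$ induced by $\D\Phi^t$.
We write $[w]\in N$ for the class of $w\in\T Q|_M$, and $\tilde v$ for the lift of $v\in N$ orthogonal to $\T M$.
For $\xi\in\T^*_xM$ put $\xi_t=\xi\circ(\D\Phi^t|_{\T_xM})^{-1}$.
The set
\[
Z=\{(x,\xi):x\in M,\ 0\neq\xi\in\T_x^*M,\ \xi(f(x))=0\}
\]
is invariant under $(x,\xi)\mapsto(x_t,\xi_t)$.
If $d\geq 2$, it projects onto $M$.

Let $R$ be a $C^r$ vector field on $Q$ which near $M$ is the vertical vector $R(q)=q-h_f(\pi q)$.
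It vanishes on $M$, and its derivative induces the identity on $N$.
Hence
\begin{equation}\label{eq:ftau}
f_\tau=f+\tau R
\end{equation}
has the same flow on $M$ as $f$, and its normal flow is $e^{\tau t}A^t$.

Finally, recall that a vector field is \emph{Kupka--Smale} if its equilibria and closed orbits are hyperbolic and their stable and unstable manifolds meet transversely.
Such fields are residual in the $C^r$ and $C^\infty$ topologies, and have countably many closed orbits \cite[Ch.~3]{PdM82}.

\subsection{Defects of top-order derivatives}

For maps between open subsets of Euclidean spaces, we write $u_k\wto u$ if $u$ is $C^r$ and, on compact sets, the $u_k$ are bounded in $C^{r-1,1}$ and converge to $u$ in $C^{r-1}$.
The \emph{defect}
\[
\Delta u_k=\D^ru_k-\D^ru
\]
is then a bounded sequence of $r$-linear maps, defined almost everywhere.
The symbol $o(1)$ denotes a term tending to zero in $L^\infty$ on compact sets as $k\to\infty$.

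\begin{Lem}\label{lem:chain}
Let $u_k\wto u$ and $F_k\wto F$.
Suppose that the $F_k$ are $C^r$, or that $u$ is a diffeomorphism.
Then $F_k\circ u_k\wto F\circ u$ and
\[
\Delta(F_k\circ u_k)=\D F(u)\,\Delta u_k+(\Delta F_k)(u_k)\circ(\D u)^{\otimes r}+o(1).
\]
If $u$ is a diffeomorphism, then also $u_k^{-1}\wto u^{-1}$.
\end{Lem}

\begin{proof}
Under either assumption, Fa\`a di Bruno's formula holds almost everywhere.
It expresses $\D^r(F_k\circ u_k)$ as
\[
\D F_k(u_k)\,\D^ru_k+\D^rF_k(u_k)\circ(\D u_k)^{\otimes r}
\]
plus terms containing only derivatives of order less than $r$.
Those terms converge uniformly.
So do $\D F_k(u_k)$ and $\D u_k$, because $r\geq 2$, and $\D^rF(u_k)\to\D^rF(u)$, because $F$ is $C^r$.
Subtracting the formula for $F\circ u$ gives the claim.
The last statement follows from the inverse function theorem.
\end{proof}

Up to $o(1)$, defects therefore transform as tensors under changes of coordinates, and we measure them with the Riemannian metric.
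In particular, if $P_k\wto0$ are $C^r$ vector fields on $Q$, then
\begin{equation}\label{eq:size}
\|P_k\|_{C^r}\leq C\sup|\Delta P_k|+o(1),
\end{equation}
where $C$ does not depend on the chart in which $P_k$ was built.

\subsection{Lyapunov exponents and strong stable disks}

We use the following theorem of Schreiber \cite{Sch98}.

\begin{Lem}\label{lem:unif}
Let $\varphi_t(x)$ be a continuous subadditive cocycle over a semiflow on a compact metric space.
If $\lim\varphi_t/t<0$ almost everywhere for every ergodic invariant probability measure, then there are $C,\kappa>0$ with $\varphi_t\leq C-\kappa t$ for all $t\geq0$.
\end{Lem}

Suppose that $N=N^s\oplus N^u$ is a continuous invariant splitting over a compact forward invariant set $\Lambda\subset M$.
For an ergodic measure $\mu$ on $\Lambda$, let $\lambda^s(\mu)$ be the largest Lyapunov exponent on $N^s$ (or $-\infty$ if $N^s=0$), and let $\chi(\mu)$ be the smallest exponent on $\T M$.
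The next lemma is a form of the strong stable manifold theorem.

\begin{Lem}\label{lem:disk}
Suppose that, for every ergodic $\mu$ on $\Lambda$, the exponent $\lambda^s(\mu)$ is negative and smaller than all exponents on $\T M$ and on $N^u$.
Then $N^s$ lifts to a continuous invariant subbundle $E^s\subset\T Q|_\Lambda$.
Through each $x\in\Lambda$ there is a $C^1$ disk tangent to $E^s_x$ whose points $y$ satisfy $\dist(y_t,x_t)\leq C\dist(y,x)$ for all $t\geq0$.
\end{Lem}

\begin{proof}
Let $F\supset\T M$ be the preimage of $N^u$ in $\T Q|_\Lambda$.
Its exponents are those of $\T M$ and of $N^u$.
By Lemma~\ref{lem:unif}, both $\|A^t|_{N^s}\|$ and $\|A^t|_{N^s}\|/\mn(\D\Phi^t|_F)$ decay exponentially, uniformly on $\Lambda$.
For $v\in N^s$, consider the lifts $\D\Phi^{-t}\widetilde{A^tv}$ of $v$.
Over a unit time interval they change by $\D\Phi^{-t}$ of a vector tangent to $M$ of size $O(|A^tv|)$.
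They therefore converge uniformly as $t\to\infty$, and the limits form $E^s$.

For large $T$, the numbers $a_j=\|\D\Phi^T|_{E^s}\|$ at the points $x_{jT}$, $j\geq0$, satisfy $a_j\leq\frac12$ and $4a_j\leq\mn(\D\Phi^T|_F)$.
Magnify the exponential chart at $x_{jT}$ by the factor $\prod_{i<j}(2a_i)^{-1}\geq1$.
In these charts $\Phi^T$ is a uniformly hyperbolic sequence of maps with bounded second derivatives.
The disk is its local stable manifold, given by the Hadamard--Perron theorem \cite[Thm~6.2.8]{KH95}.
\end{proof}

\begin{Lem}\label{lem:crit}
Let $N=N^s\oplus N^u$ be a continuous invariant splitting over $M$.
Suppose that
\begin{equation}\label{eq:goal}
\lambda^s(\mu)<\min\{0,\,r\chi(\mu)\}\qquad\text{for every ergodic }\mu,
\end{equation}
and that the same holds for $N^u$ after reversing time.
Then $M$ is an $r$-NHIM.
\end{Lem}

\begin{proof}
Lemma~\ref{lem:disk} gives $E^s$.
For $0\leq i\leq r$ we have $\lambda^s(\mu)<i\chi(\mu)$, so Lemma~\ref{lem:unif} applies to $\log\|\D\Phi^t|_{E^s}\|-i\log\mn(\D\Phi^t|_{\T M})$.
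This is the first inequality in \eqref{eq:nhim}.
The second follows by reversing time.
\end{proof}

\section{A \texorpdfstring{$C^r$}{Cr} persistent manifold is an \texorpdfstring{$r$}{r}-NHIM}\label{sec:main}

\begin{Th}\label{th:main}
Let $r\geq2$, and let $M$ be a compact connected boundaryless $C^r$ invariant manifold of a $C^r$ vector field $f$.
The following are equivalent.
\begin{enumerate}
\item[(i)] $M$ is an $r$-NHIM.
\item[(ii)] $M$ is $C^r$ persistent.
\item[(iii)] $M=\Inv(f,U)$ for a compact neighborhood $U$ of $M$, and, for $g$ in a $C^r$ neighborhood of $f$, the sets $\Inv(g,U)$ are graphs of $C^r$ sections with uniformly bounded $C^r$ norms.
\end{enumerate}
\end{Th}

\begin{Rem}
The implication (i)$\Rightarrow$(ii) is the classical persistence theorem \cite{Fen71}, \cite[Thm~4.1]{HPS77}; see also \cite[Cor.~2.2]{BB13}.
The implication (ii)$\Rightarrow$(iii) is immediate.
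What we prove is (iii)$\Rightarrow$(i).
\end{Rem}

\begin{Rem}
As in Ma\~n\'e's theorem, it matters that the perturbed manifold is all of $\Inv(g,U)$.
The equilibrium of $\dot y=-y^3$ is not hyperbolic, yet every nearby equation has a nearby equilibrium.
See \cite[\S3]{BB13} for further examples.
\end{Rem}

The definitions for a diffeomorphism are the same, with integer times.

\begin{Co}\label{co:diffeo}
Let $r\geq 2$.
A compact connected boundaryless $C^r$ invariant manifold $M$ of a $C^r$ diffeomorphism $F$ of $Q$ is $C^r$ persistent if and only if it is an $r$-NHIM.
\end{Co}

\begin{proof}
Only necessity needs proof.
Write $F=F_0\circ L$, where $F_0$ is a $C^\infty$ diffeomorphism and $L$ is $C^1$-close to the identity.
Interpolating along geodesics gives an isotopy $L_t$ from the identity to $L$, constant near $t=0$ and $t=1$, with $L_t$ and $\partial_tL_t$ of class $C^r$.
On the smooth mapping torus of $F_0$, the vector field $f=\partial_t+(\partial_tL_t)\circ L_t^{-1}$ is $C^r$, and its return map to $Q\times\{0\}$ is $F$.

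Let $\widehat M$ be the suspension of $M$, and let $\widehat U$ be a compact neighborhood of $\widehat M$ which meets $Q\times\{0\}$ inside $U$.
If $g$ is $C^r$-close to $f$, then its return map $G$ is $C^r$-close to $F$.
The set $\Inv(g,\widehat U)$ is contained in the $g$-saturation of $\Inv(G,U)$.
This saturation is a manifold $C^r$-close to $\widehat M$, so it lies in $\widehat U$ and equals $\Inv(g,\widehat U)$.
By Theorem~\ref{th:main}, $\widehat M$ is an $r$-NHIM.
Its bundles $E^s$ and $E^u$ lie in the kernel of the invariant form $dt$, so \eqref{eq:nhim} at integer times gives the claim.
\end{proof}

\subsection{Overview of the proof of Theorem \ref{th:main}}\label{sec:overview}

With \S\ref{sec:generic} in mind, we deduce (i) from the following two hypotheses, both of which follow from (iii).

\begin{enumerate}
\item[(H1)] There are a compact neighborhood $U$ of $M$, an open ball $\U$ about $f$ in the space of $C^r$ vector fields, and a constant $K$, such that $M=\Inv(f,U)$ and, for each $g\in\U$, the set $M_g=\Inv(g,U)$ is the graph of a section $h_g$ with $\|h_g\|_{C^{r-1,1}}\leq K$.
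\item[(H2)] Either every $M_g$ is $C^r$, or $f$ is Kupka--Smale.
\end{enumerate}

We assume (H1) and (H2) for the rest of \S\ref{sec:main}.
For $g_k,g\in\U$ we have
\begin{equation}\label{eq:cont}
g_k\to g\ \text{in }C^1\quad\Longrightarrow\quad h_{g_k}\to h_g\ \text{in }C^{r-1}.
\end{equation}
Indeed, the $h_{g_k}$ are precompact in $C^{r-1}$, and any limit has a $g$-invariant graph in $U$, which must be $M_g$.
After shrinking $\U$, all $M_g$ thus lie in a small neighborhood of $M$ in the interior of $U$.

Suppose $d\geq2$.
The proof has three steps.
First, we use ripples to prove two estimates for the normal flow weighted by $|\xi_t|^r$ (Proposition~\ref{prop:est}).
For one of them we prescribe a rippled manifold and find a vector field that leaves it invariant.
For the other we prescribe a rippled vector field and examine its invariant manifold.
Second, these estimates imply that the weighted flow is hyperbolic over $Z$ (Proposition~\ref{prop:split}).
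This gives the splitting of $N$, and it gives \eqref{eq:goal} for all measures except those on repelling equilibria and closed orbits of $\Phi^t|_M$.
Third, we show that a failure of \eqref{eq:goal} at such an orbit produces an extra orbit in $U$.

\subsection{Preliminary results}

When $g\in\U$ and $M_g$ is $C^r$, we use the symbols $\Phi^t,N,A^t,\xi_t$ also for the objects attached to $(g,M_g)$, and write $Z_g$ for the analogue of $Z$.
Constants called $C$ depend only on $Q$, $\pi$, $\U$ and $K$.

\begin{Lem}\label{lem:bound}
There is a constant $C_0$ with the following property.
Let $g_k,g\in\U$, with $g_k\to g$ in $C^1$ and $M_g$ of class $C^r$.
Let $\gamma$ be a local $C^r$ parametrization of $M_g$, and let $\gamma_k\wto\gamma$ take values in $M_{g_k}$.
Then
\[
\bigl|[\Delta\gamma_k]\circ(\D\gamma^{-1})^{\otimes r}\bigr|\leq C_0+o(1).
\]
\end{Lem}

\begin{proof}
We have $\gamma_k=h_{g_k}\circ(\pi\gamma_k)$, and $h_{g_k}\wto h_g$ by \eqref{eq:cont}.
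By Lemma~\ref{lem:chain},
\[
\Delta\gamma_k=\D h_g\,\Delta(\pi\gamma_k)+(\Delta h_{g_k})(\pi\gamma_k)\circ(\D\pi\,\D\gamma)^{\otimes r}+o(1).
\]
The first term is tangent to $M_g$, and $\Delta h_{g_k}$ is bounded in terms of $K$.
\end{proof}

\begin{Prop}\label{prop:est}
Let $d\geq2$.
There is $K_1>1$ such that the following hold for every $(x,\xi)\in Z$.
\begin{enumerate}
\item[(a)] For every finitely supported sequence $v_j\in N_{x_j}$, $j\in\Z$,
\[
\max_j|v_j|\,|\xi_j|^r\leq K_1\max_j|v_j-A^1v_{j-1}|\,|\xi_j|^r .
\]
\item[(b)] For every $e\in N_x$ and $T>1$ there is $w\in N_x$ such that
\begin{align*}
|A^tw|\,|\xi_t|^r&\leq K_1|e|\,|\xi|^r &&(-T\leq t\leq0),\\
|A^t(w+e)|\,|\xi_t|^r&\leq K_1|e|\,|\xi|^r &&(1\leq t\leq T).
\end{align*}
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\U'$ be the ball about $f$ with half the radius of $\U$.
In Steps 1--3 we prove (a) and (b), with one constant $K_1$, for all $g\in\U'$ such that $M_g$ is $C^r$, and all $(x,\xi)\in Z_g$ such that $t\mapsto x_t$ is injective.
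Step 4 passes to the limit.

\medskip\noindent\emph{Step 1: a long flow box.}
Let $\psi(y,z)$, with $y\in\R^{d-1}$ and $z\in\R^{\dim Q-d}$ small, be a $C^r$ parametrization of a transversal to $g$ at $x=\psi(0,0)$.
Choose it so that $\psi^{-1}(M_g)=\{z=0\}$ and so that $\D_z\psi(0,0)$ is orthogonal to $\T_xM_g$.
Given a compact time interval $I$, the map
\[
\Psi(t,y,z)=\Phi^t(\psi(y,z))
\]
is a $C^r$ diffeomorphism on a neighborhood of $I\times\{0\}$.
Then $\gamma(t,y)=\Psi(t,y,0)$ parametrizes a piece of $M_g$.
Since $\xi(g(x))=0$, a linear change of $y$ makes $dy_1=\xi$ on $\T_xM_g$.
The function $S=y_1\circ\Psi^{-1}$ is then a first integral of $g$ in the box, and
\[
|dS(x)|=|\xi|,\qquad dS|_{\T_{x_t}M_g}=\xi_t .
\]
Smoothing $\Psi^{-1}$ gives a single $C^\infty$ chart containing the orbit segment.
Below we take $I$ long enough and compute in this chart.

Let $\vartheta$ be the $r$-th derivative of the cosine, and let $\sigma>0$ be a small constant, fixed below.

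\medskip\noindent\emph{Step 2: proof of (a).}
Put $e_j=v_j-A^1v_{j-1}$.
After shifting time and scaling, we may assume that $v_j=0$ unless $0<j<n$, and that $\max|e_j||\xi_j|^r=1$.
Define vectors $p_0=0$ and
\[
p_j=p_{j-1}+\D\Psi(j,0,0)^{-1}\tilde e_j\qquad(1\leq j\leq n).
\]
Since $\D\Psi(t,0,0)=\D\Phi^{t-s}\D\Psi(s,0,0)$, induction gives $[\D\Psi(j,0,0)p_j]=v_j$.
In particular, the $z$-component of $p_n$ is zero.

Let $a(y)\in[0,1]$ be a smooth bump function equal to $1$ near $0$, and put
\[
\omega_k(y)=\sigma k^{-r}a(y)\cos(ky_1),
\qquad
\gamma_k^j(t,y)=\Psi\bigl((t,y,0)+\omega_k(y)p_j\bigr).
\]
For fixed $y$, each $\gamma^j_k(\cdot,y)$ is a trajectory of $g$.
By Lemma~\ref{lem:chain}, $\gamma^j_k\wto\gamma$ and
\begin{equation}\label{eq:dgamma}
\Delta\gamma_k^j=\sigma a(y)\vartheta(ky_1)\,\D\Psi(t,y,0)p_j\otimes dy_1^{\otimes r}+o(1).
\end{equation}
Choose a smooth partition of unity $\eta_0,\dots,\eta_n$ on $\R$, with $|\eta_j'|\leq2$, such that $\eta_0=1$ for $t\leq0$, $\eta_n=1$ for $t\geq n$, and only $\eta_{j-1}$ and $\eta_j$ are nonzero on $[j-1,j]$.
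Thus $\eta_j(j)=1$.
Put $\gamma_k=\sum_j\eta_j(t)\gamma_k^j$.
Its failure to solve the differential equation is
\[
E_k=\partial_t\gamma_k-g(\gamma_k)
=\sum_j\eta_j'\gamma_k^j+\Bigl(\sum_j\eta_j\,g(\gamma_k^j)-g(\gamma_k)\Bigr).
\]
The right side shows that $E_k$ is $C^r$ and that $E_k\wto0$.
It vanishes outside $B_0=[0,n]\times\supp a$.
By Lemma~\ref{lem:chain}, both terms in the parentheses have defect $\D g(\gamma)\sum\eta_j\Delta\gamma^j_k+o(1)$, so these defects cancel.
For $t\in[j-1,j]$ we are left with
\[
\Delta E_k=\sigma a(y)\vartheta(ky_1)\,\eta_j'(t)\,\D\Psi(t,y,0)(p_j-p_{j-1})\otimes dy_1^{\otimes r}+o(1).
\]
At $y=0$ the vector appearing here is $\D\Phi^{t-j}\tilde e_j$, and $dy_1\circ\D\gamma^{-1}=\xi_t$.
Since $|t-j|\leq1$, we have $|\D\Phi^{t-j}\tilde e_j||\xi_t|^r\leq C$.
Hence, if $\supp a$ is small enough,
\begin{equation}\label{eq:dE}
\bigl|\Delta E_k\circ(\D\gamma^{-1})^{\otimes r}\bigr|\leq C\sigma+o(1).
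\end{equation}

For large $k$, the map $\pi\gamma_k$ is a diffeomorphism on a fixed neighborhood of $B_0$.
Let $\beta\in[0,1]$ be a smooth function equal to $1$ near $\gamma(B_0)$ and supported close to that set.
Define a $C^r$ vector field by
\[
P_k(q)=\beta(q)\,E_k\bigl((\pi\gamma_k)^{-1}(\pi q)\bigr),
\]
extended by zero.
By Lemma~\ref{lem:chain}, \eqref{eq:dE} and \eqref{eq:size}, we have $P_k\wto0$ and $\|P_k\|_{C^r}\leq C\sigma+o(1)$.
So if $\sigma$ is small, depending only on $C$ and the radius of $\U$, then $g_k=g+P_k$ lies in $\U$ for large $k$.

Outside $B_0$ the map $\gamma_k$ takes values in $M_g$; for $t\geq n$ this is because $p_n$ has no $z$-component.
Replacing the part of $M_g$ over $\pi\gamma_k(B_0)$ by $\gamma_k(B_0)$ therefore gives a $C^r$ graph.
By construction $g_k$ is tangent to this graph, and the graph lies in $U$ for large $k$.
So it is $M_{g_k}$, and Lemma~\ref{lem:bound} applies to $\gamma_k$.
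Here $\Delta\gamma_k$ is continuous, so we may evaluate at $t=j$ and at points $y\to0$ with $|\vartheta(ky_1)|=1$.
By \eqref{eq:dgamma} we get $\sigma|v_j||\xi_j|^r\leq C_0$.
This proves (a) for any $K_1\geq C_0/\sigma$.

\medskip\noindent\emph{Step 3: proof of (b).}
Let $|e|=|\xi|=1$.
The curve $V(t)=\D\Phi^t(x)\tilde e$ is $C^r$, since it solves a linear equation with $C^{r-1}$ coefficients.
Let $\eta(t)\in[0,2]$ be smooth, supported in $(0,1)$ and of integral $1$.
Let $a(y,z)\in[0,1]$ be a smooth bump function equal to $1$ near $0$.
Define a $C^r$ vector field by
\[
P_k(\Psi(t,y,z))=\sigma k^{-r}\cos(ky_1)\,a(y,z)\,\eta(t)\,V(t),
\]
extended by zero.
Then $P_k\wto0$ and
\[
\Delta P_k=\sigma\vartheta(kS)\,a\,\eta\,V\otimes dS^{\otimes r}+o(1).
\]
If $\supp a$ is small, then $|V|$ and $|dS|$ are at most $C$ on the support of $P_k$.
By \eqref{eq:size}, $g_k=g+P_k$ again lies in $\U$ for large $k$, provided that $\sigma$ is below a constant depending only on $C$ and the radius of $\U$.
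We fix one $\sigma$ for Steps 2 and 3.

By \eqref{eq:cont} and Lemma~\ref{lem:chain}, near $x$ the manifold $M_{g_k}$ has an equation $z=H_k(t,y)$ with $H_k\wto0$.
Put $u_k(y)=\psi(y,H_k(0,y))$, so that $u_k\wto u=\psi(\cdot,0)$.
With $\Phi_k^t$ the flow of $g_k$, let
\[
\gamma_k(t,y)=\Phi_k^t(u_k(y))
\]
for $|t|<T+1$ and $y$ in a small ball $B$ about $0$.
These maps take values in $M_{g_k}$, and $\gamma_k\wto\gamma$.

We compute the defect of $\gamma_k$.
Since $\partial_t\gamma_k=g_k(\gamma_k)$ converges in $C^{r-1}$, every component of $\Delta\gamma_k$ containing a $t$-derivative is $o(1)$.
For the remaining components, apply Lemma~\ref{lem:chain} in the variable $y$ to $\gamma_k=u_k+\int_0^tg_k(\gamma_k)\,ds$.
This gives
\[
\Delta\gamma_k=\Delta u_k+\int_0^t\Bigl(\D g(\gamma)\,\Delta\gamma_k+(\Delta P_k)(\gamma_k)\circ(\D_y\gamma)^{\otimes r}\Bigr)ds+o(1).
\]
Since $S$ is a first integral of $g$ and $|P_k|=O(k^{-r})$, we have $S(\gamma_k)=y_1+O(k^{-r})$.
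As $r\geq2$, it follows that $\vartheta(kS(\gamma_k))=\vartheta(ky_1)+o(1)$.
Variation of constants now yields
\begin{equation}\label{eq:duhamel}
\Delta\gamma_k(t,y)=\D\Phi^t(u(y))\Bigl(\Delta u_k(y)+\sigma\vartheta(ky_1)\,J(t,y)\otimes dy_1^{\otimes r}\Bigr)+o(1),
\end{equation}
where $J(t,y)=\int_0^t\eta(s)\,\D\Phi^s(u(y))^{-1}V(s)\,ds$.
Note that $J(t,0)=0$ for $t\leq0$, and $J(t,0)=\tilde e$ for $t\geq1$.

Insert \eqref{eq:duhamel} into Lemma~\ref{lem:bound}.
The sequence $\Delta u_k$ is bounded, and $\D\Phi^t(u)$, $J$ and $\D\gamma$ are continuous and independent of $k$.
After shrinking $B$ we may therefore freeze these three at $y=0$, at the cost of adding $1$ to the bound.
So for large $k$, almost every $y\in B$ and all $|t|\leq T$,
\begin{equation}\label{eq:frozen}
\Bigl|A^t\bigl[\Delta u_k(y)+\sigma\vartheta(ky_1)J(t,0)\otimes dy_1^{\otimes r}\bigr]\circ\bigl(\D\gamma(t,0)^{-1}\bigr)^{\otimes r}\Bigr|\leq C_0+1 .
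\end{equation}

Let $b\geq0$ be smooth, supported in $B$ and of integral $1$.
Along a subsequence, $\int\Delta u_k(y)\vartheta(ky_1)b(y)\,dy$ converges.
A component of $\Delta u_k$ containing a derivative in $y_i$, $i\geq2$, is the $y_i$-derivative of a Lipschitz function that tends to zero uniformly.
Integration by parts in $y_i$ shows that it contributes nothing to the limit.
The limit thus has the form $w_0\otimes dy_1^{\otimes r}$.
Also $\int\vartheta(ky_1)^2b\,dy\to\frac12$.
Integrating the tensor in \eqref{eq:frozen} against $\vartheta(ky_1)b(y)\,dy$, we obtain
\[
\bigl|A^t[w_0+\tfrac\sigma2J(t,0)]\bigr|\,|\xi_t|^r\leq C_0+1\qquad(|t|\leq T).
\]
This is (b), with $w=2[w_0]/\sigma$ and $K_1=2(C_0+1)/\sigma$.

\medskip\noindent\emph{Step 4: all points of $Z$.}
Each instance of (a) or (b) involves a bounded time interval, and $w$ in (b) is bounded by the case $t=0$.
By \eqref{eq:cont}, both statements therefore pass to limits of triples $(g,x,\xi)$.

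Let $g\in\U'$ be Kupka--Smale with $M_g$ of class $C^r$.
Since $d\geq2$, points with injective orbits are dense in $M_g$.
So the estimates hold at all $(x,\xi)\in Z_g$ with $g(x)\neq0$.
If $g(x)=0$, then $\D g(x)$ is invertible on $\T_xM_g$, so it maps some tangent vector to a nonzero vector of $\ker\xi$.
Approaching $x$ in that direction shows that $(x,\xi)$ is a limit of points of $Z_g$ at which $g\neq0$.
Hence the estimates hold on all of $Z_g$.

If $f$ is Kupka--Smale, we are done.
Otherwise every $M_g$ is $C^r$, by (H2), and it suffices to approximate $(x,\xi)\in Z$ by points of $Z_g$ with $g\to f$ Kupka--Smale.
If $f(x)\neq0$, any such sequence of fields will do.
If $f(x)=0$, first perturb the linear part at $x$ to make this equilibrium hyperbolic.
Nearby Kupka--Smale fields $g$ have an equilibrium near $x$.
It lies in $M_g$, and $Z_g$ contains all nonzero covectors over it.
\end{proof}

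\begin{Prop}\label{prop:split}
Let $d\geq2$.
There are a continuous invariant splitting $N=N^s\oplus N^u$ over $M$ and constants $C,\kappa>0$ such that, for all $(x,\xi)\in Z$ and $t\geq0$,
\begin{equation}\label{eq:split}
\|A^t|_{N^s_x}\|\,|\xi_t|^r\leq Ce^{-\kappa t}|\xi|^r,
\qquad
\|A^{-t}|_{N^u_x}\|\,|\xi_{-t}|^r\leq Ce^{-\kappa t}|\xi|^r .
\end{equation}
In particular, for each ergodic measure, all exponents on $N^s$ are smaller than all exponents on $N^u$.
\end{Prop}

\begin{proof}
Fix $\zeta=(x,\xi)\in Z$ and $0\neq v\in N_x$, and put $b_j=|A^jv||\xi_j|^r$.
Given integers $p<q<n$, let $c_j$ rise from $c_p=0$ to $c_q=1$ and then fall to $c_n=0$, with $c_j-c_{j-1}$ proportional to $1/b_j$ on each of the two stretches.
Let $c_j=0$ elsewhere.
Proposition~\ref{prop:est}(a) for $v_j=c_jA^jv$ reads
\[
\min\Bigl\{\sum_{p<j\leq q}\frac1{b_j},\ \sum_{q<j\leq n}\frac1{b_j}\Bigr\}\leq\frac{K_1}{b_q}.
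\]
Suppose that $b_j$ is bounded for $j\geq0$, and let $n\to\infty$.
The first sum, call it $\Sigma_q$, then satisfies $\Sigma_q\leq K_1/b_q=K_1(\Sigma_q-\Sigma_{q-1})$.
Thus $\Sigma_{q-1}\leq(1-1/K_1)\Sigma_q$, and
\[
b_q\leq K_1(1-1/K_1)^{q-p-1}\,b_{p+1}\qquad(p<q).
\]
If instead $b_j$ is bounded for $j\leq0$, letting $p\to-\infty$ gives in the same way
\[
b_q\leq K_1(1+1/K_1)^{-(n-q-1)}\,b_n\qquad(q<n).
\]

Let $N^s(\zeta)$ and $N^u(\zeta)$ be the subspaces of vectors for which $b_j$ is bounded for $j\geq0$ and for $j\leq0$, respectively.
They are invariant.
The two displayed bounds show that they satisfy \eqref{eq:split} and intersect trivially.
Letting $T\to\infty$ in Proposition~\ref{prop:est}(b) shows that they span $N_x$.
By \eqref{eq:split} they form closed sets as $\zeta$ varies, so, being complementary, they depend continuously on $\zeta$.

It remains to see that they do not depend on $\xi$.
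The fiber of $Z$ over $x$, modulo scalars, is a projective space.
It is connected, so $\dim N^s(x,\xi)$ depends only on $x$.
If $v\in N^s(\zeta)$ and $v'\notin N^s(\zeta)$, then $|A^tv|/|A^tv'|\to0$ as $t\to\infty$, a statement in which $\xi$ does not appear.
Any two of the spaces $N^s(x,\xi)$ are therefore nested, and hence equal.
The same argument applies to $N^u$.
Since $Z$ modulo scalars is compact and projects onto $M$, the resulting splitting over $M$ is continuous.
Finally, \eqref{eq:split} gives $\|A^t|_{N^s_x}\|\leq C^2e^{-2\kappa t}\,\mn(A^t|_{N^u_x})$.
\end{proof}

\subsection{The proof of Theorem \ref{th:main}}

\begin{proof}[Proof of Theorem \ref{th:main}]
We show that (H1) and (H2) imply (i).
The case $d\leq1$ is treated in Appendix~\ref{app:low}, so let $d\geq2$.
Take the splitting and the constant $\kappa$ from Proposition~\ref{prop:split}.
The hypotheses are symmetric under time reversal, so by Lemma~\ref{lem:crit} it suffices to prove \eqref{eq:goal}.
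By a \emph{source} we mean an equilibrium or closed orbit which is hyperbolic and repelling for the flow restricted to $M$.

\medskip\noindent\emph{Measures not carried by a source.}
We claim that every such ergodic $\mu$ satisfies
\begin{equation}\label{eq:good}
\chi(\mu)\leq0\qquad\text{and}\qquad\lambda^s(\mu)\leq r\chi(\mu)-\kappa .
\end{equation}
At a typical point $x$, consider the covectors that annihilate all Oseledets subspaces of $\T_xM$ except the one with exponent $\chi(\mu)$.
The nonzero ones have exponent $-\chi(\mu)$.
If one of them annihilates $f(x)$, then \eqref{eq:split} gives the second inequality in \eqref{eq:good}.

If $\mu$ sits on an equilibrium, then $f(x)=0$, and $\chi(\mu)\leq0$ because the equilibrium is not a source.
Otherwise $f(x)$ is a nonzero vector in the Oseledets subspace with exponent $0$, so again $\chi(\mu)\leq0$.
The required covector then exists unless $\chi(\mu)=0$ and this exponent is simple.

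In that last case $\mu$ is carried by a repelling closed orbit, by a standard argument.
For the reversed flow on $M$, a typical point $x$ has a Pesin stable disk of dimension $d-1$, transverse to the flow \cite{PS89}.
A late return of $x$ close to itself gives a return map that contracts this disk into itself.
The fixed point lies on a closed orbit to which $x$ converges, and this orbit carries $\mu$.
We have excluded such measures, so \eqref{eq:good} is proved.
It implies \eqref{eq:goal}.

\medskip\noindent\emph{Sources.}
For a source $\Gamma$ we have $\chi(\Gamma)\geq0$, so \eqref{eq:goal} says that $\lambda^s(\Gamma)<0$.
Suppose that $\lambda^s(\Gamma)\geq0$.
Choose $0<\tau<\kappa$ such that the field $f_\tau$ of \eqref{eq:ftau} lies in $\U$, and such that $\Gamma$ is hyperbolic in $Q$ for $f_\tau$.
The graph $M$ is invariant under $f_\tau$, so
\begin{equation}\label{eq:iso}
\Inv(f_\tau,U)=M .
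\end{equation}
From now on we use the flow of $f_\tau$, whose normal exponents are those of $f$ plus $\tau$.

Let $W$ be a local unstable manifold of $\Gamma$ in $Q$, so small that its backward orbits stay in $U$.
It contains a neighborhood of $\Gamma$ in $M$.
Over $\Gamma$, at least one exponent on $N^s$ is now positive, and hence so are all exponents on $N^u$.
Thus $\T W/\T M$ strictly contains $N^u$ over $\Gamma$.
Consequently
\[
\dim W\geq d+\rank N^u+1,
\qquad
\T_xW/\T_xM+N^s_x=N_x\quad\text{for }x\in M\text{ near }\Gamma .
\]

Fix such a point $x\notin\Gamma$, and let $\Lambda$ be the closure of its forward orbit.
The point $x$ lies on no source.
Since sources repel, $\Lambda$ contains none.
By \eqref{eq:good}, every ergodic $\mu$ on $\Lambda$ satisfies $\lambda^s(\mu)+\tau<r\chi(\mu)\leq\chi(\mu)\leq0$.
So Lemma~\ref{lem:disk} applies to $f_\tau$ and gives a disk $W'$ through $x$ whose tangent space projects isomorphically onto $N^s_x$.

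The manifolds $W$ and $W'$ are transverse at $x$, and their intersection has dimension at least $1$.
Near $x$, the disk $W'$ meets $M$ only in $x$.
So there are points $y\in W\cap W'$ arbitrarily close to $x$ and not in $M$.
The backward orbit of such a point stays in $U$ because $y\in W$, and its forward orbit stays in $U$ because $y\in W'$.
This contradicts \eqref{eq:iso}.
\end{proof}

\section{Generic loss of smoothness}\label{sec:generic}

A NHIM can be smoother than its spectral gap predicts, as happens for product systems.
The next theorem shows that this is exceptional.

\begin{Th}\label{th:generic}
Let $r\geq2$.
There is a residual set of $C^r$ vector fields $f$ on $Q$ with the following property: a compact connected boundaryless $1$-NHIM of $f$ is a $C^r$ submanifold if and only if it is an $r$-NHIM.
\end{Th}

\begin{proof}
An $r$-NHIM of a $C^r$ vector field is always $C^r$ \cite[Thm~4.1]{HPS77}, so we prove the converse.

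For each $j\geq1$, every closed $C^1$ submanifold of $Q$ is a graph in the open unit disk bundle of some smooth tubular neighborhood whose fibers have diameter less than $1/j$.
This is an open condition on the submanifold, and the $C^1$ topology is second countable.
So one countable family of tubular neighborhoods serves for all submanifolds and all $j$.

For $\pi$ in this family and an integer $K$, let $\mathcal F(\pi,K)$ be the set of $C^r$ vector fields which leave invariant some graph in the closed unit disk bundle, with $C^{r-1,1}$ norm at most $K$.
This set is closed, by the Arzel\`a--Ascoli theorem, so its boundary is nowhere dense.
The Kupka--Smale fields lying on none of these countably many boundaries form a residual set.

Let $f$ belong to it, and let $M$ be a $1$-NHIM of $f$ of class $C^r$.
By the $C^1$ persistence theorem, $M=\Inv(f,U)$ for a compact neighborhood $U$, and $\Inv(g,U)$ is a connected manifold of dimension $\dim M$ for all $g$ near $f$.
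Choose $\pi$ in the family such that $M$ is a graph and the closed disk bundle lies in $U$.
Then $f\in\mathcal F(\pi,K)$ for some $K$, and so $f$ is an interior point of $\mathcal F(\pi,K)$.
For $g$ near $f$, the invariant graph that this provides is a closed manifold of dimension $\dim M$ inside $\Inv(g,U)$, so it equals $\Inv(g,U)$.
Thus (H1) holds, and (H2) holds because $f$ is Kupka--Smale.
By the proof of Theorem~\ref{th:main}, $M$ is an $r$-NHIM.
\end{proof}

\section{Applications to attracting manifolds}\label{sec:appl}

The global results of \cite{EKR18} assume normal attraction.
By Theorem~\ref{th:main}, for manifolds without boundary this assumption on rates can be replaced by the qualitative assumption that the attractor is robust.

\begin{Co}\label{co:lin}
Let $M$ be asymptotically stable and $C^r$ persistent, with $r\geq2$.
Then $M$ is an $r$-NAIM.
Its basin of attraction is a topological disk bundle over $M$ isomorphic to $E^s$, and the flow on the basin is topologically conjugate to $\D\Phi^t|_{E^s}$.
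\end{Co}

\begin{proof}
By Theorem~\ref{th:main}, $M$ is an $r$-NHIM.
If $E^u$ were nonzero, some orbit outside $M$ would converge to $M$ in backward time, contradicting stability.
The remaining statements are \cite[Cor.~1 and Cor.~4]{EKR18}, which hold for every compact boundaryless $1$-NAIM.
\end{proof}

The following example has no periodic orbit at which a loss of smoothness could be computed.

\begin{Ex}
Herman \cite{Her81} constructed a smooth minimal diffeomorphism $F_0$ of a closed manifold $M$ with positive topological entropy.
Let $-\nu$ be the infimum of its Lyapunov exponents over all ergodic measures.
By Ruelle's inequality, $\nu>0$.
For $\lambda>0$, let $F$ be a diffeomorphism of $M\times S^1$ equal to $(x,v)\mapsto(F_0(x),e^{-\lambda}v)$ near $v=0$.
Then $M\times\{0\}$ is an $r$-NAIM exactly when $\lambda>r\nu$.
By Corollary~\ref{co:diffeo}, this is also the exact range in which it is $C^r$ persistent.
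\end{Ex}

\section{Conclusion}\label{sec:concl}

For every integer $r\geq2$, the spectral gap condition of Fenichel and of Hirsch, Pugh and Shub is necessary for the conclusion of their theorem.
Together with Ma\~n\'e's theorem, this identifies the persistent isolated invariant manifolds in each class $C^r$ with $r$ a positive integer.
In particular, a manifold that is $C^r$ persistent is also $C^1$ persistent.
For $C^r$ generic vector fields, the gap also decides whether a NHIM is $C^r$.

Several questions are not settled here.
We have not treated noninteger $r$ or manifolds with boundary.
Our definition of persistence, like Ma\~n\'e's, includes isolation, so the question of \cite{BB13} remains open for manifolds that persist without being isolated.
Finally, our ripples use the fact that the perturbation and the manifold are measured in the same norm.
We do not know whether persistence as a $C^r$ manifold under perturbations that are small in a stronger norm, such as $C^\infty$, already forces $r$-normal hyperbolicity.

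\appendix

\section{Invariant manifolds of dimension at most one}\label{app:low}

If $d\leq1$, there is no room for ripples transverse to the flow.
In this appendix we deduce from (H1) that $M$ is an $r$-NHIM by classical arguments.

Since $\U$ is connected and $U$ is an isolating neighborhood for every $g\in\U$, the homology Conley index of $M_g$, with coefficients in $\Z/2$, does not depend on $g$ \cite{Con78}.
Let $\iota$ be the lowest degree in which it is nonzero; the computations below show that there is such a degree.

\medskip\noindent\emph{Equilibria and closed orbits.}
Suppose that $M$ is an equilibrium or a closed orbit.
For small $\tau\neq0$ it is hyperbolic for $f_\tau$, and then $\iota$ is the number of its positive normal exponents.
This number is thus the same for $\tau>0$ and for $\tau<0$.
So no normal exponent of $f$ vanishes, and $M$ is an $r$-NHIM.

It remains to consider a circle $M$ containing an equilibrium.
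Every ergodic measure on $M$ then sits on an equilibrium.
For an equilibrium $p$, let $\iota(p)$ be the number of normal eigenvalues with positive real part.

\medskip\noindent\emph{Step 1: no normal eigenvalue is imaginary, and $\iota(p)=\iota$.}
Let $g\in\U$ be Kupka--Smale, with an equilibrium on $M_g$.
Then $M_g$ consists of alternating sources and sinks of $g|_{M_g}$, joined by arcs.
Along an arc from $p$ to $q$, the manifolds $W^u(p)$ and $W^s(q)$ meet transversely in dimension $1+\iota(p)-\iota(q)$.
Connecting orbits near the arc lie in $U$, and hence in $M_g$.
So this dimension is $1$, and $\iota(p)$ has the same value at all equilibria on $M_g$.

The Conley homology is computed by the complex generated by these equilibria, whose boundary map counts connecting orbits modulo $2$ \cite{McC88}.
This is the cellular complex of the circle, shifted by $\iota(p)$.
Hence $\iota(p)=\iota$.

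Now let $p\in M$ be an equilibrium of $f$, and let $\tau\neq0$ be small.
As in Step 4 of Proposition~\ref{prop:est}, $p$ is a limit of equilibria of Kupka--Smale fields $g\to f_\tau$.
By \eqref{eq:cont} the normal eigenvalues converge.
So $f_\tau$ has exactly $\iota$ normal eigenvalues with positive real part at $p$, for both signs of $\tau$.
This proves the claim.

\medskip\noindent\emph{Step 2: the spectral gap at equilibria.}
Suppose that an equilibrium has tangential eigenvalue $\chi<0$ and a normal eigenvalue $\alpha$ with $r\chi\leq\operatorname{Re}\alpha<0$.
Passing to $f_\tau$ with small $\tau>0$ makes both inequalities strict.
They then persist at an equilibrium $q$ of a nearby $C^\infty$ Kupka--Smale field $g$, which we choose with distinct and nonresonant eigenvalues at $q$.
By Sternberg's theorem \cite{Ste58}, $g$ is linear in smooth coordinates near $q$.

Let $s$ and $z$ be the eigencoordinates for $\chi$ and $\alpha$; here $z$ may be complex.
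Near $q$, the curve $M_g$ is a $C^{r-1,1}$ graph over $s$, and each arc entering $q$ satisfies $z=c|s|^{\alpha/\chi}$ for some constant $c$.
The exponent $\alpha/\chi$ is not an integer and has real part in $(0,r)$.
This forces $c=0$.

Now perturb $g$ slightly in a small flow box on one of these arcs, pushing the arc inside $W^s(q)$ so that it enters $q$ with $c\neq0$.
The new field $g'$ equals $g$ near $q$.
The new arc lies in $U$, and hence in $M_{g'}$.
By \eqref{eq:cont}, $M_{g'}$ is still a $C^{r-1,1}$ graph over $s$ near $q$, which is a contradiction.

Hence at every equilibrium of $f$ on $M$, the negative normal exponents are less than $\min\{0,r\chi\}$.
By time reversal, the positive ones exceed $\max\{0,r\chi\}$.

\medskip\noindent\emph{Step 3: the splitting.}
We claim that $A^t$ has no nonzero bounded orbit.
Over equilibria this follows from Step 1.
Any other point $x\in M$ converges to equilibria in both time directions.
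Let $N^s_x$ and $N^u_x$ be the spaces of normal vectors with bounded forward and backward orbits.
Under $A^t$, as $t\to\infty$, the space $N^s_x$ and any complement of it converge to the stable and unstable normal spaces of the limiting equilibrium.
So by Step 2, Lemma~\ref{lem:disk} applies on the closure of the forward orbit.
It gives a stable disk through $x$ whose tangent space projects onto $N^s_x$.
Likewise there is an unstable disk for $N^u_x$.

Suppose that $N^s_x\cap N^u_x\neq0$.
Take a thin flow box $\Psi(t,z)$, $0\leq t\leq1$, with $\Psi(0,0)=x$, and project both disks along the flow to the section $t=0$.
The projections have a common tangent vector at $0$.
So they contain nonzero points $a_i\to0$ (unstable) and $b_i\to0$ (stable) with $|a_i-b_i|=o(|a_i|)$.
Choose linear maps tending to the identity that send $a_i$ to $b_i$, and cut them off to get diffeomorphisms $L_i$ of the section which tend to the identity in $C^r$.
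Let $\eta(t)$ be smooth, equal to $0$ near $t=0$ and to $1$ near $t=1$.
In a smooth chart, put
\[
\Psi_i(t,z)=(1-\eta(t))\Psi(t,z)+\eta(t)\Psi(t,L_iz).
\]
The fields $g_i=(\partial_t\Psi_i)\circ\Psi_i^{-1}$, extended by $f$, converge to $f$ in $C^r$.
They leave $M$ invariant, since $L_i(0)=0$, so $\Inv(g_i,U)=M$.
But the $g_i$-orbit of $\Psi(0,a_i)\notin M$ leaves the box at $\Psi(1,b_i)$, and it stays close to the orbit of $x$ in both time directions.
This contradiction proves the claim.

A linear flow over a compact base which has no nonzero bounded orbit, and whose stable dimension is the same over all minimal sets, has a continuous hyperbolic splitting \cite{SS74}.
By Step 1 this applies to $A^t$.
By Step 2 the splitting satisfies the hypotheses of Lemma~\ref{lem:crit}, so $M$ is an $r$-NHIM.
\qed

\end{document}
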